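\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\OU}{\mathcal L}
\newcommand{\dimp}{\dim_{\rm par}}

\title{Unique continuation and the structure of the singular set\\ in the Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the singular set of the one-phase Stefan problem in $\R^n$ splits into two disjoint closed parts. One is a locally finite family of real analytic hypersurfaces, each lying in a single time slice. The other has parabolic Hausdorff dimension at most $n-2$, and is discrete if $n=2$. In particular, a compact piece of ice melting in the plane has finitely many singular times in every compact interval of positive times. In any dimension, if the ice is compact and the water is connected, the analytic part is empty. The main step is a unique continuation principle for two colliding fronts.
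\end{abstract}

\section{Introduction}

\subsection{The Stefan problem}
The one-phase Stefan problem describes ice at zero temperature melting in water. If $\theta\ge0$ is the temperature, its time integral $u$ solves
\begin{equation}\label{stefan}
\Delta u-\de_tu=\chi_{\{u>0\}},\qquad u\ge0,\qquad \theta=\de_tu\ge 0,\qquad \theta>0\ \text{ in }\{u>0\}
\end{equation}
in $\Omega\times(0,\infty)$, where $\Omega\subseteq\R^n$ is open and $n\ge2$. The \emph{ice} is the set $\{u=0\}$, and it shrinks in time.

By Caffarelli \cite{C77} and Kinderlehrer and Nirenberg \cite{KN77}, the free boundary $\de\{u>0\}$ is smooth outside a closed \emph{singular set} $\Sigma$. At $P=(X_P,t_P)\in\Sigma$ we have
$$
r^{-2}u(X_P+rX,\,t_P+r^2t)\to p_P(X)\qquad\text{as }r\downarrow0,
$$
where $p_P$ belongs to the class $\mathcal P$ of non-negative quadratic forms with Laplacian $1$. We write $\Sigma_m$ for the set of $P\in\Sigma$ with $\dim\{p_P=0\}=m$, and $\dimp$ for the parabolic Hausdorff dimension.

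\subsection{The singular set: examples and known results}
A melting disc in the plane produces one point of $\Sigma_0$, and its product with $\R^{n-2}$ produces an $(n-2)$-dimensional singular set. A spherical shell of ice, heated from both sides, collapses onto a whole sphere of points of $\Sigma_{n-1}$. The following is known in general.
\begin{itemize}
\item Blow-ups at singular points are unique and vary continuously, see Blanchet \cite{B06} and Lindgren and Monneau \cite{LM15}.
\item Figalli, Ros-Oton and Serra \cite{FRS} proved the sharp bound $\dimp\Sigma\le n-1$. They found a set $\Sigma^\infty\subseteq\Sigma_{n-1}$, with $\dimp(\Sigma\setminus\Sigma^\infty)\le n-2$, on which $u$ has expansions of every order, and they covered it by countably many smooth hypersurfaces. They deduced that in the plane the singular times have Hausdorff dimension zero. The bound $n-1$ was extended to general obstacles in \cite{MR}.
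\item G.~Colombo \cite{Col} covered $\Sigma^\infty$ by one smooth manifold, proved that the rest is $(n-2)$-rectifiable, and showed that almost every time is regular in $\R^4$.
\item For the elliptic obstacle problem, Franceschini and Zato\'n \cite{FZ} proved that the singular set lies on a smooth hypersurface up to a set of dimension $n-2$. In the plane, with analytic data, Sakai \cite{Sak91,Sak93} showed by complex analysis that singular points are isolated or fill analytic arcs.
\end{itemize}
The parabolic results say which manifolds contain $\Sigma$, but not which subsets of them can occur. They allow $\Sigma^\infty$ to be a Cantor set of dimension between $n-2$ and $n-1$. They also allow uncountably many singular times in the plane. To our knowledge, whether either can happen has remained open. We show that neither can.

\subsection{Main results of this paper}
Let $\Sigma^\omega$ be the set of $P\in\Sigma$ near which $\Sigma=\Gamma\times\{t_P\}$ for some real analytic hypersurface $\Gamma\subset\R^n$.

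\begin{theorem}\label{thm:main}
Let $u$ solve \eqref{stefan}. Then:
\begin{enumerate}[label={\upshape(\roman*)}]
\item $\Sigma^\omega$ is open and closed in $\Sigma$. Near $P\in\Sigma^\omega$, the ice at time $t_P$ is exactly $\Gamma$, and there is no ice at later times.
\item $\dimp(\Sigma\setminus\Sigma^\omega)\le n-2$. Locally, $\Sigma_{n-1}\setminus\Sigma^\omega$ is contained in finitely many smooth manifolds of dimension $n-2$.
\item If $n=2$, then $\Sigma\setminus\Sigma^\omega$ is locally finite.
\end{enumerate}
\end{theorem}

Part (iii) is the analogue of Sakai's dichotomy for the Stefan problem. The theorem rests on the following unique continuation principle. We write $X=(x,y)\in\R^{n-1}\times\R$.

\begin{theorem}\label{thm:uc}
Let $P_\circ\in\Sigma_{n-1}$, and choose coordinates with $P_\circ=0$ and $p_{P_\circ}=y^2/2$. There are $C^\infty$ functions $Y(x)$ and $\tau(x)$ such that, near $P_\circ$,
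\begin{equation}\label{cover}
\Sigma_{n-1}\subseteq\big\{(x,Y(x),\tau(x)):\ \nabla\tau(x)=0\big\}.
\end{equation}
Moreover, $\tau$ vanishes to infinite order at $0$ if and only if $P_\circ\in\Sigma^\omega$.
\end{theorem}

Since $\Sigma^\omega$ is closed, its components have no edge inside $\Omega$. This has global consequences.

\begin{corollary}\label{cor:global}
Let $u$ solve \eqref{stefan}, and suppose that the ice is a compact subset of $\Omega$ at some time $t_1>0$.
\begin{enumerate}[label={\upshape(\roman*)}]
\item If $n=2$, then $\Sigma\cap\{t_1\le t\le t_2\}$ consists of finitely many points and finitely many closed analytic curves, for every $t_2<\infty$. In particular, $[t_1,t_2]$ contains finitely many singular times.
\item If $\{u(\cdot,t_1)>0\}$ is connected, then $\dimp(\Sigma\cap\{t\ge t_1\})\le n-2$. If also $n=2$, there are finitely many singular points with $t_1\le t\le t_2$.
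\end{enumerate}
\end{corollary}

We make no claim about finiteness of the singular times when $n\ge3$.

\subsection{On the proofs of the main results}
We start from the idea of \cite{FZ}: compare the solution with an Ansatz whose zero set is a curved hypersurface, improve the Ansatz order by order, and glue the resulting jets by Whitney's theorem. Two-sided polynomial Ans\"atze for the Stefan problem appear in \cite{FRS}. Such expansions cannot tell a flat function from zero. We therefore replace the polynomials by exact one-sided solutions, which are analytic in space and whose errors are smaller than any power.

\subsubsection{Separation}
We first show that, for every $P\in\Sigma_{n-1}$, the ice is still an unbroken sheet over a ball of radius $r$ at time $t_P-r^{2+\beta}$. The tools are the frequency formula of \cite{FS19,FRS}, the frequency gap of Franceschini and Savin \cite{FrS} (carried over to the parabolic case in \cite{Col}), and the squared Ansatz and barrier of \cite{FZ}. We also use a decay estimate in the spirit of \cite{SY,CV}. This part overlaps with \cite{FRS,Col}, and we claim no novelty for it. We give proofs because we need it uniformly on the whole stratum.

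\subsubsection{The two fronts}
While the sheet is unbroken, the water above it and the water below it do not interact. We continue each side separately up to time $t_P$, letting the two fronts cross if they wish. The remaining time is much shorter than $r^2$, so changing $r$ affects the fronts only by $\exp(-cr^{-\beta})$.

\subsubsection{Unique continuation}
Suppose that the Taylor series of the gap between the fronts is zero. Then the gap is exponentially small near $P$. Analyticity spreads this smallness over almost the whole ball on which the sheet is known to be unbroken. Hence the sheet survives much longer, on a slightly smaller ball, and we can repeat the argument. The losses in radius are summable, so a fixed piece of the sheet survives until time $t_P$.

\subsection{Structure of the paper}
Section \ref{sec:prelim} collects known results. Section \ref{sec:sep} proves the separation, Section \ref{sec:fronts} constructs the fronts, and Section \ref{sec:uc} proves Theorem \ref{thm:uc}. Theorem \ref{thm:main} and Corollary \ref{cor:global} are proved in Section \ref{sec:geom}. The Appendix proves a uniform analyticity estimate.

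\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We set $L=\Delta-\de_t$. Balls in $\R^{n-1}$ are denoted by $B'$, and
$$
Q_r(X_0,t_0)=B'_r(x_0)\times(y_0-r,y_0+r)\times(t_0-r^2,t_0].
$$
A \emph{solution} is a non-negative function with $Lv=\chi_{\{v>0\}}$. A quantity is $O(r^\infty)$ if it is $O(r^N)$ for every $N$.

\subsection{Known results}
We use the following facts, see \cite{C77,KN77,B06,LM15} and the summary in \cite{FRS}.
\begin{enumerate}[label=(K\arabic*)]
\item $D^2u$ and $\de_tu$ are locally bounded. If $v$ is a solution and $v(X,t)>0$, then $\sup_{Q_r(X,t)}v\ge r^2/(2n+1)$. If $v,\tilde v$ are solutions, then $|v-\tilde v|$ is subcaloric.
\item At a regular point the blow-up is $\frac12(e\cdot X)_+^2$, the free boundary is locally a smooth moving hypersurface, and by Hopf's lemma its speed is positive.
\item The map $P\mapsto p_P$ is continuous on $\Sigma$, and the convergence to $p_P$ on $Q_1$ is locally uniform in $P\in\Sigma$. In particular, $\Sigma_{n-1}$ is closed.
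\item $\dimp(\Sigma\setminus\Sigma_{n-1})\le n-2$, by \cite{FRS}.
\end{enumerate}
The heat kernel bounds give the following. If $f\le M$ is subcaloric in $Q_r(X_0,t_0)$ and vanishes for $t\le t_0-\delta$, where $\delta<r^2$, then
\begin{equation}\label{gauss}
f\le CM\exp(-cr^2/\delta)\qquad\text{in }Q_{r/2}(X_0,t_0).
\end{equation}
We will also use a simple observation.
\begin{equation}\label{clean}
\parbox{0.85\textwidth}{If the ice has measure zero in a ball $B$ at time $t_0$, then $u>0$ in $B$ for $t>t_0$.}
\end{equation}
Indeed $Lu=1$ there, so $\theta$ is caloric, and the strong maximum principle applies.

\subsection{Flat one-sided solutions}
Let $\eps_0>0$ be a small dimensional constant. A solution $v$ with $\de_tv\ge0$ is \emph{flat} in $Q_\rho(X_0,t_0)$ if $|v-\frac12(y-y_0)_+^2|\le\eps_0\rho^2$ there. For functions carrying the superscript ``$-$'' we use $(y-y_0)_-$ instead.

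\begin{lemma}\label{lem:flat}
Let $v$ be flat in $Q_1$. Then, with dimensional constants:
\begin{enumerate}[label={\upshape(\roman*)}]
\item In $Q_{1/2}$ we have $\{v>0\}=\{y>g(x,t)\}$ with $|g|\le1/10$, and $v_{yy}\ge1/2$ in this set. The \emph{front} $g$, and $v$ up to the front, have $C^k$ norm at most $C_k$.
\item For $|x|<1/2$ and $-1/4<t\le0$, the function $g(\cdot,t)$ extends holomorphically to the complex ball of radius $c_0$ about $x$, and is bounded there by $1$.
\item If $\tilde v$ is also flat, then $\|g-\tilde g\|_{C^k}\le C_k\|v-\tilde v\|_{L^\infty(Q_{1/2})}^{1/4}$.
\end{enumerate}
\end{lemma}
Part (i) is the classical regularity theorem \cite{C77,KN77,CPS}, and it holds in $Q_{3/4}$ as well. Analyticity in space is due to \cite{KN78}; we prove the uniform version (ii) in the Appendix. For (iii), the bound $v\ge\frac14(y-g)_+^2$ gives $|g-\tilde g|\le2\|v-\tilde v\|_\infty^{1/2}$, and we interpolate with (i).

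We fix a dimensional $\eps_1>0$ so small that $\frac12(\nu\cdot X)_+^2$ is flat in $Q_1$, with constant $\eps_0/2$, whenever $|\nu-e_n|\le2\eps_1$.

\section{Separation on the top stratum}\label{sec:sep}
Fix a compact set $K\subseteq\Sigma_{n-1}$. All constants are uniform in $P\in K$. In this section we translate and rotate so that $P=0$ and $p_P=p=y^2/2$, and we write $\varrho=(|X|^2+|t|)^{1/2}$.

\begin{proposition}\label{prop:sep}
There are $\beta\in(0,1]$ and $r_0,c,C>0$ such that, for $r\le r_0$:
\begin{enumerate}[label={\upshape(\alph*)}]
\item $|u-p|\le Cr^3$ in $B_r\times[-r^2,r^2]$;
\item $\theta\ge c(|y|-C\varrho^{3/2})$ for $t\le0$ and $\varrho\le r_0$;
\item at time $-r^{2+\beta}$ the ice contains the graph of a polynomial $m$ over $B'_{2r}$, with $|m|+r|\nabla m|\le Cr^2$ there.
\end{enumerate}
\end{proposition}

\subsection{The frequency is at least three}
Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\gamma)$, where $d\gamma=(4\pi)^{-n/2}e^{-|X|^2/4}dX$. Set $\OU=2\Delta-X\cdot\nabla$. Recall that $H^1(\gamma)$ embeds compactly in $L^2(\gamma)$, and that the eigenfunctions of $-\OU$ with eigenvalue $k$ are the slices $t=-1$ of the $k$-homogeneous caloric polynomials.

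Fix a spatial cut-off $\zeta$, equal to $1$ in a small ball $B_{r_*}$ and supported in $B_{2r_*}$. For $p'\in\mathcal P$ set
$$
w=\zeta(u-p'),\qquad w_r(X)=w(rX,-r^2),\qquad \dot w_r=r\de_rw_r .
$$
Then, for a.e.\ $r$,
\begin{equation}\label{eqw}
\dot w_r+\OU w_r=-m_r+E_r,\qquad m_r=2r^2\chi_{\{u(r\cdot,-r^2)=0\}\cap B_{r_*/r}},\qquad\|E_r\|=O(r^\infty).
\end{equation}
Almost everywhere on $\{m_r>0\}$ we have $w_r=-r^2p'\le0$ and $\dot w_r=2w_r$. Put
$$
H=\|w_r\|^2,\qquad D=2\|\nabla w_r\|^2,\qquad I=-\langle m_r,w_r\rangle\ge0 .
$$
Testing \eqref{eqw} with $w_r$ and $\dot w_r$ gives, up to $O(r^\infty)$,
$$
\tfrac12rH'=\langle w_r,\dot w_r\rangle=D+I,\qquad rD'=2\|\dot w_r\|^2-4I .
$$
Hence, for every $\lambda$,
\begin{equation}\label{weiss}
r^{2\lambda+1}\frac d{dr}\big(r^{-2\lambda}(D-\lambda H)\big)=2\|\dot w_r-\lambda w_r\|^2+2(\lambda-2)I+O(r^\infty).
\end{equation}
As $r\downarrow0$, $r^{-2}w_r\to p-p'$ in $H^1(\gamma)$, and $p-p'$ is a harmonic quadratic form. So \eqref{weiss} with $\lambda=2$ gives $D\ge2H-O(r^\infty)$. It follows that $r^{-4}H$ is increasing up to $O(r^\infty)$, and
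\begin{equation}\label{monneau}
r^{-4}H\ge\|p-p'\|^2-O(r^\infty).
\end{equation}

From now on $p'=p$, unless stated otherwise. By (K3) and a Harnack chain, $\theta\ge cr^N$ in $B_{r/4}(re_n)\times[-4r^2,-r^2]$ for some $N$. Integrating in time gives a polynomial lower bound for $H(r)+H(2r)$. By almost monotonicity, $H(r)\ge cr^{N'}$ for some $N'$. Thus errors $O(r^\infty)$ remain $O(r^\infty)$ after division by $H$, and the frequency $\phi=D/H$ satisfies
\begin{equation}\label{almgren}
r\phi'\ge\frac{2\|\dot w_r-\phi w_r\|^2}{H}-O(r^\infty),\qquad \frac IH\le\frac{\|\dot w_r-\phi w_r\|}{H^{1/2}}+O(r^\infty).
\end{equation}
For the first inequality we used $r\phi'H=2\|\dot w_r-\phi w_r\|^2+2(\phi-2)I+O(r^\infty)$. In particular, $\phi\le C$ and $\phi(0^+)\ge2$ exists.

Let $\mathcal C$ be the finite dimensional space of functions that agree, on each half-space $\{\pm y>0\}$, with a $3$-homogeneous caloric polynomial odd in $y$. Thus $q\in\mathcal C$ has the form
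\begin{equation}\label{cubic}
q=-g_\pm(x,t)\,y+c_\pm y^3\ \text{ in }\{\pm y>0\},\qquad g_\pm=\mp a_\pm t+b_\pm(x),
\end{equation}
where $b_\pm$ are quadratic forms. We identify $q$ with its slice $t=-1$.

\begin{lemma}\label{lem:hermite}
Let $q\in H^1(\gamma)$ satisfy $q\ge0$ on $\{y=0\}$ and $\OU q+\lambda q=-\mu$, where $\mu\ge0$ is a measure on $\{y=0\}$. If $\lambda\in[2,3)$, then $\mu=0$. If $\lambda=3$, then $q\in\mathcal C$ and $b_+\ge b_-$.
\end{lemma}
\begin{proof}
The function $\bar q(y)=\int\big(q(x,y)+q(x,-y)\big)e^{-|x|^2/4}dx$ solves $2\bar q''-y\bar q'+\lambda\bar q=0$ for $y>0$, and is square integrable with weight $e^{-y^2/4}$. So it is a multiple of $\mathsf h_\lambda(y/2)$, where $\mathsf h_\lambda$ is the Hermite function. By \cite[Chapter 10]{Leb},
$$
\mathsf h_\lambda(0)=\frac{2^\lambda\sqrt\pi}{\Gamma(\frac{1-\lambda}2)},\qquad \mathsf h_\lambda'(0)=-\frac{2^{\lambda+1}\sqrt\pi}{\Gamma(-\frac\lambda2)}.
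$$
We know that $\bar q(0)\ge0$, and that $\bar q'(0^+)$ is a negative multiple of $\int e^{-|x|^2/4}d\mu$.

If $\lambda\in[2,3)$, then $\mathsf h_\lambda(0)<0$ and $\mathsf h_\lambda'(0)\le0$. This forces $\bar q'(0^+)=0$, so $\mu=0$. If $\lambda=3$, then $\bar q(0)=0$, so $q=0$ on $\{y=0\}$, and odd reflection gives $q\in\mathcal C$. Finally, $\mu\ge0$ means $g_+(x,-1)\ge g_-(x,-1)$ for all $x$, which implies $b_+\ge b_-$.
\end{proof}

\begin{lemma}\label{lem:three}
We have $\phi\ge3-O(r^\infty)$ and $H+D\le Cr^6$. Moreover, {\upshape(a)} and {\upshape(b)} of Proposition \ref{prop:sep} hold.
\end{lemma}
\begin{proof}
\textbf{Step 1.} Suppose $\lambda=\phi(0^+)<3$, and let $r_i\downarrow0$. By \eqref{almgren}, the functions $\hat w_i(s)=w_{sr_i}/H(r_i)^{1/2}$ are bounded in $H^1(\gamma)$, locally uniformly in $s>0$. Also $s\de_s\hat w_i-\lambda\hat w_i\to0$ in $L^2_{\rm loc}((0,\infty);L^2(\gamma))$. So a subsequence converges in $L^2(\gamma)$ to $s^\lambda q$, with $\|q\|=1$.

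By \eqref{eqw} and (K3), and since $w\ge0$ on $\{y=0\}$, Lemma \ref{lem:hermite} applies to $q$. Thus $q$ is an eigenfunction and $\lambda=2$. The corresponding caloric polynomial is $q_0(X)+at$. We have $a\ge0$ because $\theta\ge0$, and $a\le0$ because $q(0)\ge0$. So $q$ is a harmonic quadratic form, non-negative on $\{y=0\}$.

Set $\eta_i=r_i^{-2}H(r_i)^{1/2}$, which tends to $0$ and is bounded below by a power of $r_i$. For $p'\in\mathcal P$, \eqref{monneau} reads
$$
\|\eta_i\hat w_i(1)+p-p'\|^2\ge\|p-p'\|^2-O(r_i^\infty).
$$
Dividing by $\eta_i$ gives $\langle q,p'-p\rangle\le0$. For $\delta>0$ and small $s>0$ we may take $p'=p+s\big(q+\delta(|x|^2-(n-1)y^2)\big)$. Letting $\delta\downarrow0$ gives $q=0$, a contradiction.

\textbf{Step 2.} Hence $\phi\ge3-O(r^\infty)$. Integrating $r(\log H)'\ge2\phi-O(r^\infty)$ gives $H\le Cr^6$, and then $D\le Cr^6$. The function $|u-p|$ is subcaloric. The heat kernel representation from time $-4r^2$ and the Cauchy--Schwarz inequality therefore bound it by $CH(2r)^{1/2}+O(r^\infty)$ in $B_r\times[-r^2,r^2]$. This is (a).

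\textbf{Step 3.} By (a), $u\ge y^2/4$ in $\mathcal R=\{y>C_1\varrho^{3/2},\ \varrho<\varrho_0,\ t\le0\}$ if $C_1$ is large. The function $\psi=y+My^{3/2}-2C_1\varrho^{3/2}$ is subcaloric in $\mathcal R$ for $M$ large. If $\varrho_0$ is small, then $\psi\le0$ where $y=C_1\varrho^{3/2}$. On $\overline{\mathcal R}\cap\{\varrho=\varrho_0\}$ we have $\theta\ge c$, by compactness of $K$. Comparison gives $\theta\ge c\psi$ in $\mathcal R$. The case $y<0$ is symmetric, and (b) follows.
\end{proof}

\subsection{The Ansatz and the barrier}
Set $\omega_r=r^{-3}w_r$, $h_r=r\de_r\omega_r$ and $\mu_r=r^{-3}m_r$. Then $\omega_r$ is bounded in $H^1(\gamma)$, and
\begin{equation}\label{eqom}
\OU\omega_r+3\omega_r=-h_r-\mu_r+O(r^\infty).
\end{equation}
Consider points $P_i\in K$ and radii $r_i\to0$ for which $\|h_{r_i}\|\to0$. By Lemma \ref{lem:hermite}, a subsequence of $\omega_{r_i}$ converges in $L^2(\gamma)$ to some $q\in\mathcal C$ with $b_+\ge b_-$. Where $\zeta=1$ we have
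$$
2r^{-1}\theta(rX,-r^2)=X\cdot\nabla\omega_r-3\omega_r-h_r ,
$$
so (b) gives $a_\pm\ge c$. Thus all such limits belong to a set
$$
\mathcal C^+=\{q\in\mathcal C:\ \|q\|\le C,\ a_\pm\ge c,\ b_+\ge b_-\}.
$$

\begin{lemma}\label{lem:barrier}
For $\Lambda\ge1$ there are $\eta_\Lambda,C_\Lambda>0$ with the following property. If $q\in\mathcal C^+$, $r\le\eta\le\eta_\Lambda$ and $\|\omega_r-q\|\le\eta$, then at time $t_0=-C_\Lambda\eta^{1/2}r^2$ the ice contains the graph of $\frac12(g_++g_-)(\cdot,t_0)$ over $B'_{\Lambda r}$.
\end{lemma}
\begin{proof}
Constants may depend on $\Lambda$. Define
$$
U=\tfrac12(y-g_+)_+^2(1+c_+y)^2+\tfrac12(y-g_-)_-^2(1+c_-y)^2 .
$$
For $t\le0$ we have $g_+\ge g_-$, so the two terms have disjoint positivity sets. Expanding the squares gives
$$
U=p+q+O(\varrho^4),\qquad LU=(1+O(\varrho^2))\chi_{\{U>0\}}.
$$
Hence $L|u-U|\ge-C\varrho^2$. The heat kernel representation from time $-r^2$ gives $|u-U|\le C\eta r^3$ in $B_{2\Lambda r}\times[-r^2/2,0]$. So $\tilde u=r^{-2}u(r\cdot,r^2\cdot)$ satisfies
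$$
|\tilde u-p-rq|\le Cr\eta\qquad\text{in }B_{2\Lambda}\times[-1/2,0].
$$

Fix $|x_0|<\Lambda$ and a small $\kappa>0$, and let $m_0=\frac12(g_++g_-)(x_0,-\kappa)$. Note that $(g_+-g_-)(x_0,-\kappa)\ge2c\kappa$. Let $Z=Q_\delta((x_0,0),-\kappa)$, where $\delta=\kappa/C'$. If $C'$ is large, then $q+m_0y\le-\frac c2\kappa|y|$ in $Z$. Since $r\le\eta$,
$$
\tilde u\le\tfrac12(y-rm_0)^2-\tfrac c2r\kappa|y|+Cr\eta\qquad\text{in }Z.
$$
The function
$$
\Phi=(\tfrac12-nr)(y-rm_0)^2+r\big(|x-x_0|^2-\kappa-t\big)
$$
is non-negative in $Z$, and $L\Phi=1-r$. For $C'$ large, $\frac c2\kappa|y|-2ny^2\ge y^2$ in $Z$. So $\Phi-\tilde u\ge r(\delta^2-C\eta)$ on the parabolic boundary of $Z$. This is positive if $\kappa=C_\Lambda\eta^{1/2}$ with $C_\Lambda$ large. By comparison $\tilde u\le\Phi$ in $Z$, and so $\tilde u(x_0,rm_0,-\kappa)=0$.
\end{proof}

\subsection{The rate of convergence}
Let $\mathcal B(f,g)=2\langle\nabla f,\nabla g\rangle-3\langle f,g\rangle$ and $W(r)=\mathcal B(\omega_r,\omega_r)$. By Lemma \ref{lem:three} and \eqref{weiss},
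\begin{equation}\label{W3}
-O(r^\infty)\le W\le C,\qquad rW'\ge2\|h_r\|^2-O(r^\infty).
\end{equation}

\begin{lemma}\label{lem:loj}
For a.e.\ small $r$ we have $W(r)\le C(\|h_r\|^2+r^{1/2})$.
\end{lemma}
\begin{proof}
Otherwise there are $P_i\in K$ and $r_i\to0$ with $W\ge i(\|h\|^2+r^{1/2})$; we drop the indices. Then $h\to0$, so along a subsequence $\omega\to q_\infty\in\mathcal C^+$. Apply Lemma \ref{lem:barrier} with $q_\infty$. For each $\Lambda$ and large $i$, every vertical line over $B'_{\Lambda r}$ meets the ice at time $-r^2$ at height $O(r^2)$. The $C^{1,1}$ bound then gives
\begin{equation}\label{trace}
0\le\omega(x,0)\le C_\Lambda r\qquad\text{for }|x|<\Lambda .
\end{equation}

Write $\omega=q+\varphi$, where $q$ is the orthogonal projection of $\omega$ onto $\mathcal C$. Since $\mathcal B(q,q)=0$, \eqref{eqom} gives
$$
W+\mathcal B(\varphi,\varphi)=2\mathcal B(\omega,\varphi)=2\langle h,\varphi\rangle+2\langle\mu_r,\omega\rangle-2\langle\mu_r,q\rangle+O(r^\infty).
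$$
Here $\langle\mu_r,\omega\rangle\le0$. By (a), $|y|\le Cr^{1/2}(1+|X|)^{3/2}$ on the support of $\mu_r$, so $|q|\le Cr^{1/2}(1+|X|^2)^2$ there. Testing \eqref{eqom} with $(1+|X|^2)^2$ gives $|\langle\mu_r,q\rangle|\le Cr^{1/2}$. Therefore
$$
W+2\|\nabla\varphi\|^2\le4\|\varphi\|^2+\|h\|^2+Cr^{1/2}\le4\|\varphi\|^2+\tfrac12W .
$$
It follows that $\varphi/\|\varphi\|$ is bounded in $H^1(\gamma)$, and that $\|h\|+r^{1/4}=o(\|\varphi\|)$.

A subsequence of $\varphi/\|\varphi\|$ converges in $L^2(\gamma)$ to a unit vector $\varphi_\infty$ orthogonal to $\mathcal C$. By \eqref{eqom}, $\OU\varphi_\infty+3\varphi_\infty=0$ in $\{y\ne0\}$. By \eqref{trace}, $\varphi_\infty=0$ on $\{y=0\}$. Hence $\varphi_\infty\in\mathcal C$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sep}]
Only (c) is left. By \eqref{W3} and Lemma \ref{lem:loj}, the function $\tilde W=W+r^{1/2}$ is positive for small $r$ and satisfies
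$$
r\tilde W'\ge2\|h_r\|^2+\tfrac14r^{1/2}\ge2b\,\tilde W
$$
for some $b\in(0,1)$. So $\tilde W\le Cr^{2b}$ and $\int_0^r\|h_s\|^2\,ds/s\le Cr^{2b}$. Summing over dyadic intervals, $\|\omega_r-q\|\le Cr^b$ for some $q$. Taking a sequence of radii along which $h_r\to0$ shows that $q\in\mathcal C^+$. Apply Lemma \ref{lem:barrier} with $\Lambda=2$ and $\eta=Cr^b$. Since the ice shrinks in time, (c) holds with $\beta=b/4$.
\end{proof}

\section{The two fronts}\label{sec:fronts}
From now on we fix $P_\circ=0\in\Sigma_{n-1}$ with $p_{P_\circ}=y^2/2$, and we no longer rotate coordinates.

\subsection{Splitting the solution}
The next proof is a variant of Caffarelli's directional monotonicity argument \cite{C98}.

\begin{lemma}\label{lem:convex}
For small $R$, the function $u$ is convex in $y$ in the closed box $\{|x|\le R,\ |y|\le R,\ |t|\le R^2\}$, and the ice in this box lies in $\{|y|<R/2\}$.
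\end{lemma}
\begin{proof}
The second claim follows from Proposition \ref{prop:sep}(a). For the first, fix a small $\delta$ and rescale so that $u$ is very close to $p$ in $B_2\times(-4,4)$. For $0<s<\delta/2$ let
$$
f=s^{-2}\big(u(\cdot+se_n)+u(\cdot-se_n)-2u\big).
$$
Then $|f|\le C$, $Lf\le0$ in $\{u>0\}$, and $f\ge0$ on $\{u=0\}$. By interior estimates, $f\ge1/2$ where $|y|\ge\delta$. So $f_-$ is subcaloric, bounded and supported in a thin strip. Hence $f\ge-C\delta$, and $2f-u\ge-C\delta$, in $B_1\times(-1,1)$.

Suppose that $2f-u<0$ at a point $(X_0,t_0)\in B_{1/2}\times(-\frac12,1)$. The function
$$
2f-u+\tfrac1{2n+1}\big(|X-X_0|^2+t_0-t\big)
$$
is supercaloric in $\{u>0\}$ and non-negative on $\{u=0\}$. It is positive on the parabolic boundary of $B_{1/2}(X_0)\times(t_0-\frac14,t_0]$ if $\delta$ is small. This contradicts the minimum principle. Hence $f\ge0$ in $B_{1/2}\times(-\frac12,1)$.
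\end{proof}

We work in this box. A ball $B\subset\R^{n-1}$ is \emph{covered at time $T$} if the vertical segment over each $x\in\overline B$ meets the ice at time $T$. It is then covered at all earlier times. Over $B$ and for $t\le T$, convexity shows that $\{u>0\}$ is the disjoint union of the open sets $\{\pm u_y>0\}$. Since $u$ and $\nabla u$ vanish on the ice, the functions
$$
u^\pm=u\,\chi_{\{\pm u_y>0\}}
$$
are solutions, non-decreasing in time, with $u=u^++u^-$.

The \emph{continuations} $v^\pm$ associated with $(B,T)$ are the solutions in $B\times(-R,R)$ that equal $u^\pm$ for $t\le T$ and have lateral data $u^\pm(\cdot,T)$ for $t>T$. The function $u^\pm(\cdot,T)$ is a stationary subsolution, and $u^\pm(\cdot,T)+C(t-T)$ is a supersolution. So $\de_tv^\pm\ge0$ and
\begin{equation}\label{cont}
0\le v^\pm(\cdot,t)-u^\pm(\cdot,T)\le C(t-T)\qquad\text{for }t\ge T.
\end{equation}
Where $v^\pm$ are flat, we denote their fronts by $g^\pm$ and call $d=g^+-g^-$ the \emph{gap}. The gap may be negative for $t>T$. The fronts do not depend on the cylinder used to define them. Indeed, they agree at time $T$, when $v^\pm=u^\pm$ is monotone in $y$, and hence afterwards by continuity.

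\begin{lemma}\label{lem:local}
Let $v^\pm$ and $\tilde v^\pm$ be associated with $(B,T)$ and $(\tilde B,\tilde T)$, where $T,\tilde T\ge t_0-\delta$. Then $|v^\pm-\tilde v^\pm|\le C\delta$ over $B\cap\tilde B$ for $t\le t_0$. If all four functions are flat in $Q_\rho(X_0,t_0)$ and $\delta<\rho^2$, then
$$
\|g^\pm-\tilde g^\pm\|_{C^k}\le C_k\,\rho^{-2k}\exp(-c\rho^2/\delta)\qquad\text{on }B'_{\rho/2}(x_0)\times(t_0-\rho^2/4,t_0].
$$
\end{lemma}
\begin{proof}
The first claim follows from \eqref{cont}. For the second, $|v^\pm-\tilde v^\pm|$ is subcaloric and vanishes for $t\le t_0-\delta$. Apply \eqref{gauss} and Lemma \ref{lem:flat}(iii).
\end{proof}

\subsection{The Taylor series of the fronts}
Let $K$ be a small compact neighbourhood of $P_\circ$ in $\Sigma_{n-1}$. For $P=(x_P,y_P,t_P)\in K$ we have $p_P=\frac12(\nu_P\cdot X)^2$, with $|\nu_P-e_n|\le\eps_1$. We decrease $r_0$ when needed.

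By Proposition \ref{prop:sep}(c), the ball $B'_r(x_P)$ is covered at time $t_P-r^{2+\beta}$ for $r\le r_0$. Let $v^\pm_{P,r}$ be the associated continuations. By Proposition \ref{prop:sep}(a) and \eqref{cont},
\begin{equation}\label{flatP}
\big|v_{P,r}^\pm-\tfrac12(\nu_P\cdot(X-X_P))_\pm^2\big|\le Cr^{2+\beta}
\end{equation}
for $|x-x_P|,|y-y_P|<r$ and $-2r^2<t-t_P\le r^{2+\beta}$. So they are flat at scale $r$. Their fronts $g^\pm_{P,r}$ and their gap $d_{P,r}$ are defined on
$$
A_{P,r}=\{|x-x_P|\le r/4,\ -r^2/16\le t-t_P\le r^{2+\beta}\}.
$$

The function $\de_tv^+_{P,r}$ is non-negative and caloric above the front, and vanishes on it. By Proposition \ref{prop:sep}(b) it is at least $cr$ at $(X_P+\frac r4e_n,\,t_P-r^2/5)$. By Harnack's inequality and Hopf's lemma, $\de_tg^+=-v^+_{yt}/v^+_{yy}\le-c$. The other side is symmetric, so
\begin{equation}\label{speed}
\de_td_{P,r}\le-c_1<0\qquad\text{on }A_{P,r}.
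\end{equation}

\begin{lemma}\label{lem:time}
If $P,P'\in K$ and $\ell=|x_P-x_{P'}|$, then $|y_P-y_{P'}|\le\ell$ and $|t_P-t_{P'}|\le C\ell^{2+\beta}$.
\end{lemma}
\begin{proof}
Assume $t_{P'}\le t_P$, and let $r=8(|X_P-X_{P'}|+|t_P-t_{P'}|^{1/2})$. At time $T=t_P-r^{2+\beta}$ the gap $d_{P,r}$ is non-negative. By \eqref{speed} it is positive at earlier times, when $u=v^+_{P,r}+v^-_{P,r}$. So the free boundary over $A_{P,r}\cap\{t<T\}$ is regular, and therefore $t_P-t_{P'}\le r^{2+\beta}$. This gives $r\le16|X_P-X_{P'}|$. Finally, $u(P')=0$ and Proposition \ref{prop:sep}(a) give $|\nu_P\cdot(X_{P'}-X_P)|\le Cr^{3/2}$. Both claims follow.
\end{proof}

\begin{proposition}\label{prop:whitney}
There are $G^\pm\in C^\infty(\R^{n-1}\times\R)$ such that, for every $P\in K$ and every space-time multi-index $\alpha$,
$$
\de^\alpha G^\pm(x_P,t_P)=\lim_{r\downarrow0}\de^\alpha g^\pm_{P,r}(x_P,t_P).
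$$
At these points $G^+=G^-=y_P$, $\nabla_xG^+=\nabla_xG^-$ and $\de_t(G^+-G^-)\le-c_1$.
\end{proposition}
\begin{proof}
For $r/2\le r'\le r$, \eqref{flatP} and Lemma \ref{lem:local} give
\begin{equation}\label{tele}
\|g^\pm_{P,r}-g^\pm_{P,r'}\|_{C^k(A_{P,r'})}\le C_kr^{-2k}\exp(-cr^{-\beta}).
\end{equation}
Summing over dyadic scales, we find $\|g^\pm_{P,r}\|_{C^k(A_{P,r})}\le C_k$. We also find that the limits in the statement exist, and are attained with error $O(r^\infty)$. Call them $J^\pm_\alpha(P)$.

Let $P\ne P'$ in $K$, and let $\ell=|x_P-x_{P'}|$, which is positive by Lemma \ref{lem:time}. For $r=C\ell$ with $C$ large, $(x_{P'},t_{P'})\in A_{P,r}$. By Lemma \ref{lem:local}, $v^\pm_{P,r}$ and $v^\pm_{P',\ell}$ differ by $O(\ell^{2+\beta})$ in $Q_\ell(X_{P'},t_{P'})$. So both are flat there, and the same lemma gives
$$
\de^\alpha g^\pm_{P,r}(x_{P'},t_{P'})=J^\pm_\alpha(P')+O(\ell^\infty).
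$$
Taylor's formula for $g^\pm_{P,r}$ now yields, for $|\alpha|\le N$,
$$
\Big|J^\pm_\alpha(P')-\sum_{|\alpha'|\le N-|\alpha|}\frac{J^\pm_{\alpha+\alpha'}(P)}{\alpha'!}\,(x_{P'}-x_P,t_{P'}-t_P)^{\alpha'}\Big|\le C_N\ell^{N+1-|\alpha|}.
$$
These are the hypotheses of Whitney's extension theorem \cite{W34}, which gives $G^\pm$.

By \eqref{flatP} and Lemma \ref{lem:flat}(iii), the value and the spatial gradient of both fronts at $(x_P,t_P)$ converge to those of the hyperplane $\nu_P\cdot(X-X_P)=0$. The last inequality is \eqref{speed}.
\end{proof}

By the implicit function theorem, near the origin $\{G^+=G^-\}$ is the graph $t=\tau(x)$ of a smooth function. Setting $Y(x)=G^+(x,\tau(x))$, we obtain \eqref{cover}. Note that $\tau$ vanishes to infinite order at $0$ exactly when $(G^+-G^-)(\cdot,0)$ does.

\section{Unique continuation}\label{sec:uc}
In this section we assume that $\tau$ vanishes to infinite order at $0$. We write $d_s=d_{P_\circ,s}$. Thus
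\begin{equation}\label{flatjet}
\lim_{s\downarrow0}\de_x^\alpha d_s(0,0)=0\qquad\text{for all }\alpha .
\end{equation}
We use the two-constants theorem in the following form. Let $f$ be holomorphic in a plane domain, with $|f|\le1$, and let $|f|\le\eps$ on a segment $S$. Then $|f(z)|\le\eps^{\vartheta(z)}$, where $\vartheta(z)$ is the harmonic measure of $S$ seen from $z$.

\subsection{Smallness of the gap near the point}
\begin{lemma}\label{lem:small}
For small $s$ we have $|d_s(x,0)|\le\exp(-s^{-\beta/2})$ whenever $|x|\le c_0s/3$.
\end{lemma}
\begin{proof}
Fix a unit vector $e\in\R^{n-1}$. Let $s_l=2^{-l}s$ and $f_l(z)=d_{s_l}(ze,0)$. By Lemma \ref{lem:flat}(ii), $f_l$ is holomorphic for $|z|<c_0s_l$ and bounded by $2s_l\le1/2$. By \eqref{tele} and the two-constants theorem,
$$
|f_{l+1}-f_l|\le\exp(-cs_l^{-\beta})\qquad\text{for }|z|\le c_0s_l/4 .
$$
By \eqref{flatjet}, each Taylor coefficient of $f_l$ tends to $0$ as $l\to\infty$. So Cauchy's estimates bound the $k$-th coefficient of $f_0$ by
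$$
\sum_{l\ge0}\Big(\frac4{c_0s_l}\Big)^k\exp(-cs_l^{-\beta}).
$$
For $k\le2s^{-\beta/2}$ this is at most $\exp(-c's^{-\beta})$. For $|z|\le c_0s/3$, the remaining terms of the Taylor series sum to at most $\sum_{k>2s^{-\beta/2}}3^{-k}$. The claim follows.
\end{proof}

\subsection{Survival of the sheet}
\begin{proposition}\label{prop:survive}
If $r$ is small enough, then $B'_{r/8}$ is covered at time $0$.
\end{proposition}
\begin{proof}
Define
$$
\lambda_1=\beta\log\tfrac1r,\qquad\lambda_{j+1}=\lambda_j^2,\qquad t_j=-r^2e^{-\lambda_j},\qquad\rho_j=r\lambda_j^{-1/2},
$$
and let $r_1=r/4$, $r_{j+1}=r_j-3\rho_j$. Then $t_1=-r^{2+\beta}$, and $r_j\ge r/8$ for all $j$ if $r$ is small. Constants below do not depend on $j$ or $r$. Note that
$$
\rho_{j+1},\ |t_j|\ge e^{-C\lambda_j},\qquad e^{-2\lambda_j^2}\le|t_{j+1}|\le e^{-\lambda_j^2}.
$$
At step $j$ we call a quantity \emph{negligible} if it is at most $\exp(-e^{c\lambda_j})$. A negligible quantity stays negligible after multiplication by $e^{C\lambda_j^2}$.

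We prove the following three statements by induction on $j$.
\begin{enumerate}[label=(\alph*$_j$)]
\item A ball containing $B'_{r_j+\rho_j}$ is covered at time $t_j$. We call $v_j^\pm$ the associated continuations.
\item For a continuous function $y_j$, both $v_j^\pm$ are flat in $Q_{\rho_j}((x,y_j(x)),0)$ whenever $|x|\le r_j$. We call $g_j^\pm$ their fronts and $\mathsf d_j$ their gap.
\item For $|x|\le r_j$ and $t=0$, we have $|\nabla_xg_j^\pm|\le(1-2^{-j})\eps_1$ and $\de_t\mathsf d_j\le-(\frac12+2^{-j})c_1$.
\end{enumerate}
Since the ice is closed, the statements (a$_j$) imply the proposition.

For $j=1$, take $v_1^\pm=v^\pm_{P_\circ,r}$ and $y_1=0$. Then (b$_1$) follows from \eqref{flatP}, because $r^{2+\beta}\ll\rho_1^2$. Statement (c$_1$) follows from \eqref{flatP}, Lemma \ref{lem:flat}(iii) and \eqref{speed}. Now assume the three statements for some $j$.

\textbf{Step 1.} \emph{$\mathsf d_j(x,0)$ is negligible for $|x|\le r_j$.}

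Define $s$ by $s^{2+\beta}=|t_j|$. If $j=1$, then $\mathsf d_j=d_s$. If $j\ge2$, then $s\ll r$, and $v_j^\pm$ differs from $v^\pm_{P_\circ,s}$ by at most $Cs^{2+\beta}$ in $Q_s(0,0)$. So both are flat there. In either case, Lemmas \ref{lem:local} and \ref{lem:small} give
$$
|\mathsf d_j(x,0)|\le2\exp(-s^{-\beta/2})\qquad\text{for }|x|\le c_0s/3 .
$$

Fix a unit vector $e$. By (b$_j$) and Lemma \ref{lem:flat}(ii), the function $z\mapsto\mathsf d_j(ze,0)$ is holomorphic and bounded by $1$ in the $c_0\rho_j$-neighbourhood of $[-r_j,r_j]$. Let $S=[-\sigma,\sigma]$, where $\sigma=c_0\min\{s,\rho_j\}/3$. Its harmonic measure is at least $c/\log(1/\sigma)\ge c/\lambda_j$ on the disc $|z|\le c_0\rho_j/2$. By a Harnack chain of $Cr/\rho_j$ discs, it is at least $c\lambda_j^{-1}\exp(-C\lambda_j^{1/2})$ on $[-r_j,r_j]$. Since $s^{-\beta/2}\ge e^{\beta\lambda_j/6}$, the two-constants theorem gives
$$
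|\mathsf d_j(x,0)|\le\exp\Big(-c\lambda_j^{-1}\exp\big(\tfrac\beta6\lambda_j-C\lambda_j^{1/2}\big)\Big)\qquad\text{for }|x|\le r_j .
$$
This is negligible.

\textbf{Step 2.} \emph{$B'_{r_j-\rho_j}$ is covered at time $t_{j+1}$.}

We have $|\de_t^2\mathsf d_j|\le C\rho_j^{-3}\le e^{C\lambda_j}$. So (c$_j$) gives $\de_t\mathsf d_j\le-c_1/3$ for $t_{j+1}\le t\le0$. By Step 1,
$$
\mathsf d_j(x,t_{j+1})\ge\tfrac14c_1|t_{j+1}|\qquad\text{for }|x|\le r_j .
$$
Fix $|x_0|\le r_j-\rho_j$, and let $X_0=(x_0,y_j(x_0))$. In $Q_{\rho_j/2}(X_0,0)\cap\{t\le t_{j+1}\}$ the positivity sets of $v_j^+$ and $v_j^-$ are disjoint. So $V=v_j^++v_j^-$ is a solution there, and it equals $u$ for $t\le t_j$. Since $\rho_j^2/|t_j|=e^{\lambda_j}/\lambda_j$, estimate \eqref{gauss} shows that $|u-V|$ is negligible in $Q_{\rho_j/4}(X_0,0)\cap\{t\le t_{j+1}\}$.

Let $X_*$ be the point over $x_0$ midway between the two fronts at time $t_{j+1}$. The fronts have bounded slope and $V$ is non-decreasing in time, so $V=0$ in $Q_{c|t_{j+1}|}(X_*,t_{j+1})$. In this cylinder $u$ is negligible, hence much smaller than $|t_{j+1}|^2$. By the non-degeneracy in (K1), $u(X_*,t_{j+1})=0$. This proves the claim, and with it (a$_{j+1}$).

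\textbf{Step 3.} \emph{Proof of {\upshape(b$_{j+1}$)} and {\upshape(c$_{j+1}$)}.}

Set $y_{j+1}=g_j^+(\cdot,0)$, and fix $|x|\le r_{j+1}$. On the front of $v_j^\pm$ we have $\de_tv_j^\pm=0$ and $D^2v_j^\pm=\nu\otimes\nu$, where $\nu$ is the unit normal. We apply Taylor's formula, with the bounds of Lemma \ref{lem:flat}(i) at scale $\rho_j$. It shows that, in $Q_{\rho_{j+1}}((x,y_{j+1}(x)),0)$, each $v_j^\pm$ is within $C\lambda_j^{-1/2}\rho_{j+1}^2$ of a half-space solution centred at $(x,y_{j+1}(x))$. Here we used $\rho_{j+1}/\rho_j=\lambda_j^{-1/2}$ and, for $v_j^-$, Step 1. By (c$_j$), the normal of this half-space solution is within $\eps_1$ of $\pm e_n$.

By Lemma \ref{lem:local},
$$
|v^\pm_{j+1}-v_j^\pm|\le C|t_j|=C\lambda_j^2e^{-\lambda_j}\rho_{j+1}^2 .
$$
So all four functions are flat in this cylinder, which proves (b$_{j+1}$). Since $\rho_{j+1}^2/|t_j|=e^{\lambda_j}/\lambda_j^2$, the same lemma shows that the first derivatives of $g_{j+1}^\pm-g_j^\pm$ at $(x,0)$ are negligible. This gives (c$_{j+1}$).
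\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uc}]
We proved \eqref{cover} in Section \ref{sec:fronts}. If $P_\circ\in\Sigma^\omega$, then the blow-up at each point of $\Gamma$ vanishes on the tangent plane of $\Gamma$. So $\Gamma\times\{0\}\subseteq\Sigma_{n-1}$, and $\Gamma$ is a graph in the $y$ direction. By \eqref{cover}, $\tau\equiv0$ near $0$.

Conversely, let $\tau$ vanish to infinite order at $0$. By Proposition \ref{prop:survive}, the functions $u^\pm$ are solutions over $B'_{r/8}$ up to time $0$. They are flat in $Q_{r/8}(0,0)$, by Proposition \ref{prop:sep}(a). Their gap $d(\cdot,0)$ is real analytic near $0$. By Lemma \ref{lem:local}, applied in $Q_s(0,0)$ with $s\downarrow0$, its derivatives at $0$ are the limits in \eqref{flatjet}. Hence $d(\cdot,0)\equiv0$ near $0$.

So, near the origin, the ice at time $0$ is exactly the analytic hypersurface $\Gamma=\{y=g^+(x,0)\}$. Its points are singular, because the ice has zero density there. For $t<0$ the gap is positive by Hopf's lemma, so the free boundary is regular. For $t>0$ there is no ice, by \eqref{clean}. Thus $P_\circ\in\Sigma^\omega$.
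\end{proof}

\section{The geometry of $\Sigma$}\label{sec:geom}

\subsection{All dimensions}
\begin{proof}[Proof of Theorem \ref{thm:main} (i) and (ii)]
The set $\Sigma^\omega$ is open in $\Sigma$ by definition, and the description of the ice near its points was just obtained. Suppose that $P_i\in\Sigma^\omega$ and $P_i\to P_\circ$. Then $P_\circ\in\Sigma_{n-1}$ by (K3), and we apply Theorem \ref{thm:uc} at $P_\circ$. By \eqref{cover}, $\tau$ is constant near $x_{P_i}$ for large $i$. So all derivatives of $\tau$ vanish at $0$, and $P_\circ\in\Sigma^\omega$. This proves (i).

Now let $P_\circ\in\Sigma_{n-1}\setminus\Sigma^\omega$. By Theorem \ref{thm:uc}, there are a direction $e$ and an integer $k\ge2$ such that $\de_e^k\tau\ne0$ near $0$. Hence, near $0$,
\begin{equation}\label{strata}
\{\nabla\tau=0\}\subseteq\bigcup_{i=1}^{k-1}\big\{\de_e^i\tau=0,\ \de_e^{i+1}\tau\ne0\big\}.
\end{equation}
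Each set on the right is a smooth manifold of dimension $n-2$. By Lemma \ref{lem:time}, the map $x_P\mapsto P$ is Lipschitz for the parabolic distance. So $\dimp(\Sigma_{n-1}\setminus\Sigma^\omega)\le n-2$, and (K4) completes the proof of (ii).
\end{proof}

\subsection{The plane}
\begin{proof}[Proof of Theorem \ref{thm:main} (iii)]
Since $\Sigma\setminus\Sigma^\omega$ is closed, it suffices to show that each of its points $P_\circ$ is isolated in $\Sigma$.

\textbf{Step 1.} Let $P_\circ\in\Sigma_0$. By (K3), there is $r>0$ such that, for every singular point $P$ near $P_\circ$, the ice in $B_r(X_P)$ at time $t_P$ is the single point $X_P$. By \eqref{clean}, there is no ice in this ball afterwards. Given two such singular points, we apply this to the earlier one and find that they coincide.

\textbf{Step 2.} Let $P_\circ=0\in\Sigma_1\setminus\Sigma^\omega$. By Rolle's theorem, $\tau'$ has finitely many zeros near $0$. So we may choose the box of Lemma \ref{lem:convex} so that $P_\circ$ is the only point of $\Sigma_1$ in it. We must exclude that points of $\Sigma_0$ accumulate at $P_\circ$.

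For small $|x|$, let $\sigma(x)$ be the last time $t\le R^2$ at which the vertical segment over $x$ meets the ice. It is well defined by Proposition \ref{prop:sep}(c). We record two properties.

First, if $(x,y,t)\in\Sigma_0$, then $\sigma(x)=t$ and $x$ is a strict local maximum of $\sigma$. Indeed, by convexity the ice on each vertical segment is an interval. So, by Step 1, the ice over $x$ at time $t$ is the single point $(x,y)$, and it disappears immediately. Since the ice is closed, any ice over nearby $x'$ at time $t$ would be close to $(x,y)$, and there is none.

Second, $\sigma$ is lower semicontinuous. It suffices to show that if $u(X,t)=0$ and $t'<t$, then $X$ is interior to the ice at time $t'$. Otherwise $(X,s)$ is a free boundary point for all $s\in(t',t)$. For $s\ne0$ it is regular or belongs to $\Sigma_0$. In both cases $u(X,\cdot)>0$ right after time $s$, a contradiction.

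\textbf{Step 3.} Suppose that $\sigma$ has strict local maxima at $x_1<x_2$, of the same sign, both coming from points of $\Sigma_0$. Then $\sigma$ attains its minimum over $[x_1,x_2]$ at an interior point $x_*\ne0$. Let $J$ be the interval of ice over $x_*$ at time $t_*=\sigma(x_*)$.

All points of $J$ melt right after $t_*$, so they are free boundary points. They are not in $\Sigma_0$, since $x_*$ is not a strict local maximum. So they are all regular, and none is interior to the ice at time $t_*$. Hence the vertical line through $J$ is tangent to the boundary of the ice at each point of $J$. Since $J$ is connected, the ice near $J$ lies on one side of this line, say in $\{x\le x_*\}$.

The ice is closed, so the segments over points $x$ slightly larger than $x_*$ contain no ice at time $t_*$. Thus $\sigma(x)<t_*$, contradicting minimality. We conclude that near $P_\circ$ there are at most three points of $\Sigma_0$, one for each of the cases $x<0$, $x=0$ and $x>0$. So $P_\circ$ is isolated.
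\end{proof}

\subsection{Compact ice}
\begin{proof}[Proof of Corollary \ref{cor:global}]
The set $\Sigma\cap\{t_1\le t\le t_2\}$ is compact. By Theorem \ref{thm:main}(i), its intersection with $\Sigma^\omega$ is a finite union of sets $\Gamma\times\{t_0\}$, where each $\Gamma$ is a compact connected analytic hypersurface. Together with Theorem \ref{thm:main}(iii), this gives (i).

For (ii), it suffices to show that no such $\Gamma$ exists. Suppose that one does. It separates $\R^n$ into two components, and it is contained in the ice for $t\le t_0$. The connected set $\{u(\cdot,t_1)>0\}$ therefore misses one of the components, which we call $E$. Then $E\cap\Omega$ is non-empty and is contained in a compact subset of $\Omega$, namely the ice at time $t_1$. So it is both open and closed in $E$, and hence $E$ is a bounded subset of $\Omega$.

The subcaloric function $u$ vanishes on the parabolic boundary of $E\times(t_1,t_0]$. So $u(\cdot,t_0)=0$ in $E$. This is impossible, because near $\Gamma$ the ice at time $t_0$ is exactly $\Gamma$.
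\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:flat}(ii)}
We combine the Legendre transform of \cite{KN77} with the parameter trick of Angenent \cite{An}. By part (i) and interpolation, if $\eps_0$ is small, then $v$ is close to $y^2/2$ in $C^5$ on $\{v>0\}\cap Q_{3/4}$. So $z=v_y$ can be used as a coordinate in place of $y$. The function $\psi(x,z,t)=yz-v$ is $C^4$-close to $z^2/2$, and satisfies
$$
\psi_t=\Delta_x\psi-\frac{1+|\nabla_x\psi_z|^2}{\psi_{zz}}+1\quad\text{for }z>0,\qquad \psi(x,0,t)=0,\qquad \psi_z(x,0,t)=g(x,t).
$$
The linearization of this equation at $z^2/2$ is the heat equation.

Choose smooth cut-off functions $\chi_1,\chi_2$ of $(x,z,t)$, supported where $\psi$ is defined, with $\chi_1=1$ near the support of $\chi_2$. We require $\chi_2=1$ near $\{|x|\le1/2,\ z=0,\ -1/4\le t\le0\}$. The function $\hat\psi=z^2/2+\chi_1(\psi-z^2/2)$ solves the same equation in $\{z>0,\ -1<t\le0\}$, with an additional source $f$. This source is small in parabolic $C^{1/2}$, and vanishes near the support of $\chi_2$ and near $t=-1$.

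For small $\xi\in\R^{n-1}$, consider
$$
\psi_\xi(x,z,t)=\hat\psi\big(x+\xi\chi_2(x,z,t),z,t\big).
$$
It has the same initial and boundary values as $z^2/2$. It solves an equation with the same source $f$, whose coefficients depend holomorphically on $\xi$. For $f=0$, this equation is solved by $z^2/2$ for every $\xi$.

We apply the holomorphic implicit function theorem at $(\xi,f)=(0,0)$, in complex parabolic H\"older spaces of functions vanishing at $t=-1$. The linearized problem is invertible by Schauder theory. If $c_0$ and $\eps_0$ are small, it follows that $\xi\mapsto\psi_\xi-z^2/2$ extends holomorphically to $\{\xi\in\mathbb C^{n-1}:|\xi|<c_0\}$, with $C^{2,1/2}$ norm at most $1$. For $|x|<1/2$ and $-1/4<t\le0$ we have $\de_z\psi_\xi(x,0,t)=g(x+\xi,t)$, which proves the claim. \qed

\end{document}
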